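\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\df}{\textbf}
\newcommand{\leb}{\mathcal{L}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\ex}{\mathcal{E}}
\newcommand{\net}{\mathcal{S}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title[Minimal allocations and matchings]{Minimal allocations and matchings
in the plane have exponent $5/12$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}\sloppypar
Place $n$ independent uniform points in a square of area $n$, and divide the
square into cells of unit area, one for each point, so as to minimize the
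mean distance from a site to its point. The cells are star-shaped, and the
mean distance is known to be of order $(\log n)^{1/2}$. We prove that a
typical cell is much shorter than this: its diameter is
$(\log n)^{5/12+o(1)}$. Moreover, the logarithm of the diameter is
asymptotically normal, with mean $\frac5{12}\log\log n$ and variance
$\frac16\log\log n$. The same law holds for a typical edge of the
minimum-length matching between two independent samples.
\end{abstract}

\maketitle

\section{Introduction}

Let $Y_1,\dots,Y_n$ be independent uniform points in the square
$\Omega:=[0,\sqrt n]^2$; this is a Poisson process conditioned to have $n$
points. Write $\leb$ for Lebesgue measure. A \df{fair allocation} is a
measurable map $\Phi:\Omega\to\{Y_1,\dots,Y_n\}$ with $\leb\Phi^{-1}(Y_i)=1$
for every $i$. The \df{cell} of $Y_i$ is the support of the restriction of
$\leb$ to $\Phi^{-1}(Y_i)$. The \df{minimal allocation} is the fair
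allocation that minimizes $\int_\Omega|\Phi(x)-x|\,dx$. Similarly, given a
second independent sample $Y_1',\dots,Y_n'$, the \df{minimal matching} is the
perfect matching between the two samples that has the least total Euclidean
length. Both are almost surely unique, up to null sets.

Two recurring questions about allocations to random points are how large the
cells are and whether they can be connected; see e.g.\ \cite{grav,hhp}. For a
Poisson process in the whole plane, Krikun \cite{krikun} obtained connected
cells, and Holroyd and Martin \cite{hm} obtained cells that are also bounded,
by a construction that they describe as not especially canonical. In a square
there is a canonical choice with these properties, since each cell of the
minimal allocation is star-shaped about its own point \cite{gkpr}. We ask how
large its cells are.

Much is known about the \emph{mean} distance. Ajtai, Koml\'os and Tusn\'ady
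\cite{akt} proved that it has order $\sqrt{\log n}$. When squared distances
are minimized instead, the leading constant was predicted in \cite{clps} and
established in \cite{ast}. Recently Armegioiu, Goldman, Grotto and Trevisan
\cite{aggt} identified the constant for matching on the torus for every
finite power $p\geq1$; see also \cite{avt,copw,hwwm}. The optimizer itself
has been studied mainly for strictly convex costs \cite{agt,gho,hmo}. For
$p=2$ it is close to a linear function of the empirical measure \cite{agt},
and typical distances are comparable to the mean. For ordinary length, to our
knowledge, the order of the typical distance was not known. We show that it is
governed by a different exponent, and we find its limit law.

\begin{thm}\label{main}
Let $D$ be either of the following:
\begin{itemize}
\item[(a)] the diameter of the cell of the minimal allocation that contains
an independent uniform site of $\Omega$; or
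\item[(b)] the length of a uniformly chosen edge of the minimal matching.
\end{itemize}
Then, as $n\to\infty$,
\[
\frac{\log D-\frac5{12}\log\log n}{\sqrt{\frac16\log\log n}}
\]
converges in distribution to a standard Gaussian. In (a), the same holds for
the distance from the site to its point.
\end{thm}

In particular, all but $o(n)$ of the edges have length
$(\log n)^{5/12+o(1)}$, with high probability. Almost all of the total length
$\asymp n\sqrt{\log n}$ therefore comes from a vanishing fraction of the
edges.

Here is a heuristic explanation of the exponent. Average the flow of mass over
a box around a typical site. As the box shrinks, this average $M$ is a
martingale in $\R^2$. Let $t$ be a suitable multiple of the logarithm of the
side of the box, so that $t$ is the time remaining. The fluctuations of the
points force $M$ to move, but we may choose its covariance rate $S$ subject
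only to $\det S\geq1$. The aim is to minimize the final value of $\E|M|$, so
the value function satisfies
\begin{equation}\label{hjb}
V_t=\inf_{\det S=1}\tfrac12\operatorname{tr}(S\nabla^2V)=\sqrt{\det\nabla^2V},
\qquad V(m,0)=|m|.
\end{equation}
When $|m|\gg\sqrt t$ the solution is close to $|m|+3t^2/|m|^3$, and the
optimal $S$ has radial eigenvalue $|m|^2/(6t)$. Hence $|M|$ behaves like a
geometric Brownian motion with variance $\frac16$ per unit of $\log t$. It
starts near $(\log n)^{1/2}$ and runs for time $\log\log n$, and
$\frac12-\frac1{12}=\frac5{12}$.

We claim no novelty for the description of the leading-order cost, for which
see \cite{aggt}. The difficulty here is that the leading-order cost does not
detect the behaviour in Theorem~\ref{main}. Almost all of the time
$\log\log n$ is spent at scales with $t=o(\log n)$, where the choice of $S$
matters only through the correction $t^2/|m|^3$, which ends up being about
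$(\log n)^{-5/4}$. We prove upper and lower bounds inside a typical box that
agree to within a small fraction of this correction, and deduce that the true
flow follows the optimal control.

The only result on random matching that we use is the upper bound of
\cite{akt}. Test functions built one scale at a time also go back to that
paper, and the use of linear elliptic equations to \cite{ast,clps}.
Lemma~\ref{swap} is a form of the div--curl lemma of Murat and Tartar
\cite{murat}. The iteration of an excess in Section~\ref{sec-excess} is a
standard device of regularity theory, applied to quadratic transport in
\cite{gho}. Diffusions indexed by logarithmic scale, and log-normal limits,
occur in other critical planar problems; see e.g.\ \cite{dg,mow}.

The heuristic suggests that an edge chosen with probability proportional to
its length satisfies Theorem~\ref{main} with $\frac7{12}$ in place of
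$\frac5{12}$. We have not proved this. It would also be interesting to know
whether a typical cell has a limiting random shape after a suitable
area-preserving linear map.

\section{Flux and blocks}

We treat both problems together. Let $\mu:=\sum_i\delta_{Y_i}$. In case (a)
let $\nu:=\leb|_\Omega$ and $\kappa:=1$. In case (b) let
$\nu:=\sum_i\delta_{Y_i'}$ and $\kappa:=2$. Put $\xi:=\mu-\nu$, and let
$\chi$ be the coupling of $\nu$ and $\mu$ given by the minimal allocation or
matching. Define the \df{flux} $j$ and the \df{length measure} $a$ by
\[
j:=\int\!\!\int_0^1(y-x)\,\delta_{x+s(y-x)}\,ds\,d\chi,\qquad
a:=\int\!\!\int_0^1|y-x|\,\delta_{x+s(y-x)}\,ds\,d\chi.
\]
Then $-\dv j=\xi$ and $|j|\leq a$. The upper bound of \cite{akt} states that
$\E\,a(\R^2)\leq Cn\sqrt{\log n}$ in case (b), and case (a) follows by
averaging over the second sample.

By Kantorovich duality there is a $1$-Lipschitz function $u_0$ on $\R^2$,
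which we choose measurably, with $u_0(y)-u_0(x)=|y-x|$ for $\chi$-almost all
$(x,y)$. In case (a) it follows that $u_0$ increases at unit rate along the
segment from any site of a cell to its point. Mollifying $u_0$ gives a smooth
$1$-Lipschitz function $u$ such that the non-negative measure
$a-\nabla u\cdot j$ has total mass at most $1$.

We will use the parameters
\begin{gather*}
T:=\log n,\qquad\lambda:=\log T,\qquad\sigma:=\frac{\kappa\log2}{4\pi},\\
g:=\lceil\lambda^2\rceil,\qquad\Delta:=g^{150},\qquad
k_0:=\Delta^{10},\qquad k_1:=\Delta^{12}.
\end{gather*}
Throughout, $n$ is large, $c$ and $C$ are positive absolute constants that may
change from line to line, and \df{whp} means with probability tending to $1$.
A random variable $Z$ is \df{negligible} if $\E|Z|=O(T^{-N})$ for every fixed
$N$, uniformly in any parameters involved. An event is negligible if its
indicator is. For example, $T^C2^{-g}$ is negligible, and so is the sum or
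maximum of $T^C$ negligible variables. We write $Z\approx Z'$ if $Z-Z'$ is
negligible, and $Z\preceq Z'$ if $(Z-Z')^+$ is.

Let $K$ be the largest multiple of $4\Delta$ with $2^K\leq n^{1/4}$.
Independently of the points, choose $z$ uniformly in
$[2^K,\sqrt n-2^{K+1}]^2$, and then $U$ uniformly in $B_K:=z+[0,2^K)^2$. The
law of $U$ is within $o(1)$ of the uniform law on $\Omega$ in total variation.
For $0\leq k\leq K$, the \df{$k$-blocks} are the half-open squares of the
grid $z+2^k\mathbb Z^2$, and $B_k$ is the one containing $U$. Its lower left
corner $z_k$ has density at most $(1+o(1))/n$, so for any deterministic
$w\geq0$,
\begin{equation}\label{shift}
\E\int w(x-z_k)\,a(dx)\leq C\sqrt T\,\|w\|_1.
\end{equation}

Let $\F_k$ be generated by all the points together with $z$ and $B_k$, and
write $\E_k$ for conditional expectation given $\F_k$. For a function or
measure $w$, let $\av w_k$ be its integral over $B_k$ divided by $4^k$. As $k$
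\emph{decreases}, $\F_k$ increases and $\av w_k$ is a martingale. Set
\[
A_k:=\av a_k,\qquad M_k:=\av j_k,\qquad Q_k:=\av{\nabla u}_k.
\]
Thus $|M_k|\leq A_k$ and $|Q_k|\leq1$. By \eqref{shift} and Doob's inequality,
\begin{equation}\label{doob}
\E A_k\leq C\sqrt T,\qquad\P(\max\nolimits_kA_k>T)\leq C/\sqrt T.
\end{equation}
Most of the paper is devoted to the following statement.

\begin{prop}\label{flux}
The variable $(\log A_{k_1}-5\lambda/12)/\sqrt{\lambda/6}$ converges in
distribution to a standard Gaussian. Moreover,
$A_{k_1}-|M_{k_1}|\leq k_1^3A_{k_1}^{-3}$ whp.
\end{prop}

\section{Bands of noise}

Given $z$, the configuration of points within distance $2^K$ of $B_K$ has
density at most $C$ with respect to that of $\kappa$ independent Poisson
processes of intensity $1$. So when bounding the expectation of a non-negative
function of these points, we may assume that they are Poisson. Means and
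covariances of fields $w*\xi$ will always refer to the Poisson model. There,
$w*\xi$ is stationary, with mean $0$ and covariance $\kappa\int w\otimes w$.
We have $\E|w*\xi|\leq2\|w\|_1$, and Bernstein's inequality gives, at each
point and for $N\geq2$,
\begin{equation}\label{moment}
(\E|w*\xi|^N)^{1/N}\leq C\bigl(\sqrt N\,\|w\|_2+N\|w\|_\infty\bigr).
\end{equation}
Also, if a stationary field $Z$ has second moment at most $T^C$ and range of
dependence at most $T^C2^{k-g}$, then $\av Z_k$ has variance at most
$T^C4^{-g}$, and so
\begin{equation}\label{lln}
\av Z_k\approx\E Z.
\end{equation}

Fix a smooth radial probability density $\varphi$ that is positive on
$\{|x|\leq2\}$ and supported in $\{|x|\leq3\}$. Let
$\varphi_i(x):=4^{-i}\varphi(2^{-i}x)$ for $i\geq0$, and
$\varphi_{-1}:=\delta_0$. Let $\beta_i$ be the compactly supported radial
vector field with $-\dv\beta_i=\varphi_i-\varphi_{i+1}$. Then
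$\|\beta_i\|_1\leq C2^i$, and $\|\beta_i\|_2\leq C$ for $i\geq0$. For a set
$I$ of indices put
\[
\beta_I:=\sum_{i\in I}\beta_i,\qquad J_I:=\nabla u\cdot(\beta_I*\xi).
\]
We think of $J_I$ as the cost caused by the fluctuations at the scales in $I$.
The next lemma justifies this.

\begin{lemma}\label{swap}
Let $v$ be a locally finite vector measure. Let $R$ be an integrable,
compactly supported vector field with $-\dv R=\delta_0-\phi$, where $\phi$ is
smooth. For almost every translate $B$ of a given square,
\[
\Bigl|\int_B\nabla u\cdot(v-\phi*v+R*\dv v)\Bigr|\leq\int_{\partial B}|R|*|v|.
\]
\end{lemma}

\begin{proof}
The bracket equals $R*\dv v-(\dv R)*v=(\partial_2\psi,-\partial_1\psi)$, where
$\psi:=R_1*v_2-R_2*v_1$. Thus $\psi$ has locally bounded variation, and for
almost every $B$ the integral is, up to sign, the integral over $\partial B$
of $\psi$ times the tangential derivative of $u$.
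\end{proof}

Take $v=j$ and $R=\beta_{[-1,k-2g)}$. By \eqref{shift}, the boundary term
divided by $4^k$ has mean at most $C\sqrt T\,2^{-2g}$. Since
$A_k\approx\av{\nabla u\cdot j}_k$, we obtain for $2g\leq k\leq K$ that
\begin{equation}\label{split}
A_k\approx\av{\nabla u\cdot(\varphi_{k-2g}*j)}_k+\av{J_{[-1,k-2g)}}_k.
\end{equation}

The lemma also lets us carry a band of noise by an anisotropic field. A
\df{shape} is a positive definite symmetric matrix $S$ with $\det S=1$ and
$\|S\|\leq T^{20}$. Fix a set $\net$ of at most $T^C$ shapes, including $\Id$,
such that every shape lies within a factor $1\pm1/T$ of a member of $\net$ as
a quadratic form. Given $k$, let $G$ be the compactly supported radial
function with $\nabla G=\beta_{[-1,k-g)}$. Put $G^S(x):=G(S^{-1/2}x)$ and
$\varphi^S(x):=\varphi_{k-g}(S^{-1/2}x)$. Then
\begin{equation}\label{green}
-\dv(S\nabla G^S)=\delta_0-\varphi^S,\qquad
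\widehat{G^S}(p)=\frac{1-\widehat{\varphi^S}(p)}{p\cdot Sp}.
\end{equation}
We have $|S^{1/2}\nabla G^S(x)|\leq1/|S^{-1/2}x|$, so for any probability
density $\phi$,
\begin{equation}\label{sup}
\|S^{1/2}\nabla G^S*\phi\|_\infty\leq C\|\phi\|_\infty^{1/2}.
\end{equation}
The map $\omega\mapsto S^{1/2}\omega/|S^{1/2}\omega|$ of the unit circle has
derivative $1/(\omega\cdot S\omega)$. Hence, integrating over the circle,
\begin{equation}\label{angle}
\int\frac{d\omega}{\omega\cdot S\omega}=2\pi,\qquad
\int\frac{S^{1/2}\omega\otimes S^{1/2}\omega}{(\omega\cdot S\omega)^2}\,d\omega
=\pi\,\Id.
\end{equation}

\begin{lemma}\label{reshape}
Let $2g\leq k\leq K$ and let $S$ be a shape. Let $\beta$ be a vector field
whose $L^1$ norm and radius of support are at most $T^C2^{k-2g}$, and which is
the sum of a field of $L^1$ norm at most $T^C$ and a field of $L^2$ norm at
most $T^C$. With $b:=-\dv\beta$,
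\[
\av{\nabla u\cdot(\beta*\xi)}_k\approx\av{\nabla u\cdot(S\nabla G^S*b*\xi)}_k.
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{swap} with $v=\beta*\xi$ and $R=S\nabla G^S$. The boundary
term is negligible, because $\E|v|\leq T^C$ and $\|R\|_1\leq T^C2^{k-g}$. The
term $\varphi^S*v$ is negligible, because
$\|\varphi^S*\beta\|_2\leq\|\varphi^S\|_2\|\beta\|_1\leq T^C2^{-g}$.
\end{proof}

We will descend through the levels in steps of size $\Delta$. To the step from
$k$ to $k-\Delta$ we attach the band
\[
I_k:=[k-\Delta+g,\;k-2g).
\]
The vector $F$ in the next lemma is the increment that $M$ would have if this
band were carried with shape $S$.

\begin{lemma}\label{step}
For $\Delta\leq k\leq K$ there is an event $\G_k\in\F_k$ with negligible
complement for which the following holds. For any $\F_k$-measurable
$S\in\net$ there is an $\F_{k-\Delta}$-measurable vector $F$, vanishing off
$\G_k$, such that
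\begin{itemize}
\item[(i)] $\E_kF=0$ and $|S^{-1/2}F|\leq C\Delta$;
\item[(ii)] $\E_k[S^{-1/2}F\otimes S^{-1/2}F]=\sigma\Delta\,\Id+O(g)$ on $\G_k$;
\item[(iii)] $\E_k[M_{k-\Delta}\cdot S^{-1}F]=2\sigma\Delta+O(g)$ on $\G_k$;
\item[(iv)] $\E_k[Q_{k-\Delta}\cdot F]\approx\av{J_{I_k}}_k$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $|\net|\leq T^C$, it suffices to treat a fixed $S$ and intersect the
resulting events. Put
\[
b:=\varphi_{k-\Delta+g}-\varphi_{k-2g},\quad\Gamma:=G^S*b,\quad
\zeta:=\Gamma*\xi,\quad Z:=S^{1/2}\nabla\zeta.
\]
We have $|\hat b(p)|\leq C4^{k-2g}|p|^2$. So the term $\widehat{\varphi^S}$ in
\eqref{green} contributes at most $T^C4^{-g}$ to $\Gamma(0)$, and to
$S^{1/2}\nabla\Gamma$ in $L^2$. The radial integrals $\int\hat b\,dr/r$ and
$\int\hat b^2\,dr/r$ both equal $\Delta\log2+O(g)$. By \eqref{angle},
\begin{equation}\label{means}
\E[Z\otimes Z]=\sigma\Delta\,\Id+O(g),\qquad
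\kappa\Gamma(0)=2\sigma\Delta+O(g).
\end{equation}

We next claim that, off a negligible event,
\begin{equation}\label{unif}
\sup_{B_k}|Z|\leq C\Delta,\qquad
\max_{B'}\operatorname*{osc}_{B'}Z\leq T^C2^{-g},\qquad
\sup_{B_k}|\zeta|\leq T^C2^{k-2g},
\end{equation}
where $B'$ ranges over the $4^\Delta$ blocks of level $k-\Delta$ in $B_k$. By
\eqref{sup} and \eqref{means}, the kernel of $Z$ has supremum norm at most $C$
and $L^2$ norm at most $C\sqrt\Delta$. By \eqref{green}, both norms are at
most $T^C2^{-(k-\Delta+g)}$ for the kernel of $\nabla Z$, and at most
$T^C2^{k-2g}$ for $\Gamma$. Apply \eqref{moment} with $N=\Delta$. This bounds
the $L^N(\P)$ norms of the averages of $Z$ and $\zeta$ over $B'$. It also
bounds that of the oscillation of $Z$, which by Morrey's inequality is at most
$C2^{k-\Delta}$ times the $L^N$ average of $|\nabla Z|$ over $B'$. Taking a
maximum over $B'$ multiplies these norms by at most $4$, and a variable
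exceeds twice its $L^N$ norm with probability at most $2^{-\Delta}$. Since
$Z$ controls the oscillation of $\zeta$ on each $B'$, the claim follows.

On the event \eqref{unif} we have $|\av{\nabla\zeta}_k|\leq T^C2^{-2g}$ by the
divergence theorem. On $\G_k$, which will be a subset of this event, define
\[
F:=S\bigl(\av{\nabla\zeta}_{k-\Delta}-\av{\nabla\zeta}_k\bigr).
\]
Then $|S^{-1/2}F-Z|\leq T^C2^{-g}$ throughout $B_{k-\Delta}$, and (i) holds.
By \eqref{lln} we may require that $\av{Z\otimes Z}_k$ is within $1$ of its
mean on $\G_k$, which gives (ii). Lemma~\ref{reshape} gives (iv); the
complement of $\G_k$ contributes negligibly because
$\E\av{J_{I_k}}_k^2\leq T^C$.

The left side of (iii) equals $\av{\nabla\zeta\cdot j}_k+O(T^C2^{-g}A_k)$.
Integrating along each segment $[x,y]$, we see that
$\av{\nabla\zeta\cdot j}_k$ differs from $\av{\zeta\xi}_k$ by at most
$2\cdot4^{-k}\sup_{B_k}|\zeta|$ times the $\chi$-mass of the segments that
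meet $\partial B_k$. A segment of length $s$ meets $\partial B_k$ with
probability at most $C2^ks/n$, so this mass has mean at most $C2^k\sqrt T$.
Both errors are therefore negligible on the event \eqref{unif}. Finally,
$\int_{B_k}\zeta\,d\xi$ is $\Gamma(0)$ times the number of points in $B_k$,
plus a double Wiener--It\^o integral of $\mathbf 1_{B_k}(x)\Gamma(x-y)$. It
has mean $4^k\kappa\Gamma(0)$ and variance at most
$C4^k(\Gamma(0)^2+\|\Gamma\|_2^2)$. Hence
$\av{\zeta\xi}_k\approx\kappa\Gamma(0)$. We require that these three errors
are at most $1$ on $\G_k$, and then \eqref{means} gives (iii).
\end{proof}

\section{The excess}\label{sec-excess}

Define the \df{excess} $\ex_k$ and its expected order of magnitude $W_k$ by
\[
\ex_k:=A_k-M_k\cdot Q_k,\qquad W_k:=\frac{k^2}{(A_k+\sqrt k)^3}.
\]
Both $A_k-|M_k|$ and $A_k(1-|Q_k|)$ lie in $[0,\ex_k]$. Our first aim is to
bound $\ex_k/W_k$ by a power of $\lambda$. The tool is the following crude
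estimate, in which a constant background flow carries the noise.

\begin{lemma}\label{crude}
Let $2g\leq k\leq K$ and $-1\in I\subseteq[-1,k-2g)$. Let $0<\eps\leq1$ and
$\lambda^2\sqrt{|I|+g}\leq\theta\leq T$. On the event $\{A_k\leq T\}$,
\[
\av{J_I}_k\preceq C\eps\ex_k+\frac{C\theta^4}{(\eps A_k+\theta)^3}.
\]
\end{lemma}

\begin{proof}
We will show that for each fixed $m\in\R^2$ with $|m|\leq2T$,
\begin{equation}\label{fixedm}
\av{J_I}_k\preceq C(|m|-m\cdot Q_k)+\frac{C\theta^4}{(|m|+\theta)^3}.
\end{equation}
This then holds simultaneously on a grid of mesh $T^{-3}$. The lemma follows
on taking the grid point nearest to a vector of length $\eps A_k$ in the
direction of $Q_k$; the last term absorbs the rounding error. The proof of
\eqref{fixedm} uses no property of $u$ except that it is smooth and
$1$-Lipschitz. So we may assume $\xi=\mu-\leb$, since in case (b) we can add
the corresponding bound for $(\nu-\leb,-u,-m)$. We may also assume
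$|m|\geq\theta$, since the case $|m|=\theta$ gives $\av{J_I}_k\preceq C\theta$.

Let $\omega:=m/|m|$ and $s:=|m|/\theta$. Let $S$ have eigenvalue $s^2$ in the
direction $\omega$, and $s^{-2}$ in the perpendicular direction. We first
spread out the atoms. Let $v:=S^{1/2}(4\omega+Y)$, where $Y$ has density
$\varphi$. Then $\E v=4s\omega$ and $|v|\leq v\cdot\omega+5s^{-3}$. The field
$\alpha:=\E\int_0^1v\,\delta_{-rv}\,dr$ satisfies $-\dv\alpha=\delta_0-\phi$,
where $\phi$ is the density of $-v$. We have
$\alpha*\xi=\alpha*\mu-4s\omega$, and $\av{|\alpha|*\mu}_k$ has mean
$\|\alpha\|_1\leq4s+5s^{-3}$ and variance at most $4^{-k}\|\alpha\|_1^2$.
Therefore
\[
\av{\nabla u\cdot(\alpha*\xi)}_k\preceq4s(1-\omega\cdot Q_k)+5s^{-3},
\]
which is at most the right side of \eqref{fixedm}.

By Lemma~\ref{reshape} we may replace the remaining field
$(\beta_I-\alpha)*\xi$ by $S^{1/2}Z$, where
\[
Z:=S^{1/2}\nabla G^S*b*\xi,\qquad
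b:=\phi-\varphi_0+\sum_{i\in I,\,i\geq0}(\varphi_i-\varphi_{i+1}).
\]
The kernel of $Z$ has supremum norm at most $C$, by \eqref{sup}. Its squared
$L^2$ norm is at most $C(|I|+\lambda)$, by \eqref{green} and \eqref{angle}.
Indeed, $|\hat\phi-\hat\varphi_0|\leq\min\{T^C|p|,2,T^C/|p|\}$, while the
functions $|\hat\varphi_i-\hat\varphi_{i+1}|$ have bounded sum, and each has
bounded integral against $dr/r$. By \eqref{moment} with $N=g$, the event
$\{|Z|>\theta/2\}$ at a given point is negligible. Where $|Z|\leq\theta/2$,
the components of $S^{1/2}Z$ along and across $\omega$ are at most $|m|/2$ and
$\theta^2/(2|m|)$ in size, so
\[
\nabla u\cdot(m+S^{1/2}Z)\leq|m+S^{1/2}Z|
\leq|m|+\omega\cdot S^{1/2}Z+\theta^4/|m|^3.
\]
Elsewhere this holds with an extra term $2|S^{1/2}Z|$, whose contribution is
negligible by Cauchy--Schwarz. Averaging over $B_k$ and using \eqref{lln}
gives \eqref{fixedm}.
\end{proof}

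\begin{lemma}\label{excess}
For $\Delta\leq k\leq K/2$ we have
$\P(\ex_k>\lambda^{80}W_k)\leq C\lambda^{-3}$.
\end{lemma}

\begin{proof}
Let $\Delta\leq l\leq K$ and $i:=l-2g$. For each $x$, the measure
$a-\nabla u(x)\cdot j$ is non-negative, and $\varphi_i(x-\cdot)\geq c4^{-i}$
on the $i$-block containing $x$. Therefore
\[
\E_l\,\ex_i\leq C\av{\varphi_i*a-\nabla u\cdot(\varphi_i*j)}_l.
\]
By \eqref{shift} applied to a neighbourhood of $\partial B_l$, we have
$\av{\varphi_i*a}_l\approx A_l$. Now use \eqref{split}, and Lemma~\ref{crude}
with $\theta=\lambda^2\sqrt l$ and $\eps=\lambda^{-17}$. On $\{A_l\leq T\}$,
where $W_l\geq T^{-3}$, this gives
\[
\E_l\,\ex_i\preceq C\lambda^{-17}\ex_l+C\lambda^{59}W_l.
\]
With probability at least $1-2\lambda^{-4}$ we have
$\ex_i\leq\lambda^4\E_l\,\ex_i$ and $A_i\leq\lambda^4A_l$, and the latter
implies $W_i\geq c\lambda^{-12}W_l$. So with probability at least
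$1-C\lambda^{-4}$,
\[
\frac{\ex_i}{W_i}\leq\frac C\lambda\,\frac{\ex_l}{W_l}+C\lambda^{75}.
\]
Apply this $\lceil\lambda\rceil$ times, starting from
$l=k+2g\lceil\lambda\rceil$. The initial ratio is at most $CT^4$ if
$A_l\leq T$, and $(C/\lambda)^\lambda T^4\to0$.
\end{proof}

We also need a crude bound in the other direction, at the lowest levels.

\begin{lemma}\label{bottom}
We have
$(1+A_{k_0})^{-3}\preceq C\Delta^{-9}(A_{k_0}-|M_{k_0}|)+T^{-27}$.
\end{lemma}

\begin{proof}
Let $\Delta\leq k\leq k_0$, and suppose that $\G_k$ holds and $|M_k|\leq T^9$.
Write $M_k=|M_k|\omega$ with $|\omega|=1$, and let $s:=C_1(1+|M_k|)$ for a
large constant $C_1$. Apply Lemma~\ref{step} with an $S\in\net$ that
approximates the shape with eigenvalue $s^2$ in the direction $\omega$. The
components of $S^{-1}F$ along and across $\omega$ are at most $C_0\Delta/s$
and $C_0\Delta s$ in size, for an absolute constant $C_0$. Hence the vector
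\[
(1-2s^{-4})\,\omega+\frac{S^{-1}F}{C_0\Delta s^3}
\]
has squared length at most $(1-s^{-4})^2+s^{-4}\leq1$. Take its inner product
with $M_{k-\Delta}$ and use Lemma~\ref{step}(iii). If $C_1$ is large enough,
\[
\E_k|M_{k-\Delta}|-|M_k|\geq\frac\sigma{C_0s^3}-\frac{2|M_k|}{s^4}
\geq c(1+|M_k|)^{-3}.
\]
The left side is always non-negative, so in all cases
\[
(1+|M_k|)^{-3}\preceq C(\E_k|M_{k-\Delta}|-|M_k|)+T^{-27}.
\]
Apply $\E_{k_0}$ and average over the $\Delta^9$ values
$k=\Delta,2\Delta,\dots,k_0$. The right side telescopes. Since
$\E_{k_0}|M_k|\leq A_{k_0}$ for all $k\leq k_0$, Jensen's inequality completes
the proof.
\end{proof}

\section{The value function}

We now construct the solution of \eqref{hjb}. Gradients and Hessians of $V$
are taken in the variable $m$.

\begin{lemma}\label{value}
There is a function $V(m,t)$ on $\R^2\times(0,\infty)$ with
$V_t=\sqrt{\det\nabla^2V}>0$ such that $V(\cdot,t)$ is a $C^2$, convex,
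$1$-Lipschitz, increasing function of $|m|$. Writing
\[
S(m,t):=V_t\,(\nabla^2V)^{-1},\qquad
\|v\|_{m,t}:=|S(m,t)^{-1/2}v|/\sqrt t,
\]
it has the following properties.
\begin{itemize}
\item[(i)] $V-|m|\asymp tV_t\asymp t^2/(|m|+\sqrt t)^3$ and
$\|S(m,t)\|\asymp1+|m|^2/t$.
\item[(ii)] There is $c_0>0$ such that if $d:=\|v\|_{m,t}+|t'-t|/t\leq2c_0$,
then $\nabla^2V(m+v,t')$ lies between $e^{-Cd}\nabla^2V(m,t)$ and
$e^{Cd}\nabla^2V(m,t)$. The same holds for $V_t$ and $S$.
\item[(iii)] The function $\gamma:=t\,\nabla V\cdot S\nabla V/V^2$ satisfies
$\gamma\leq\frac34$ and $\gamma=\frac16+O(\sqrt t/V)$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider the equations, for $r\geq0$,
\begin{equation}\label{ode}
q(r)^2=\frac12\int_0^1x\,h(rx)^2\,dx,\qquad
\frac1{h(r)}=\frac1{h(0)}+\int_0^r\frac{x\,dx}{4q(x)}.
\end{equation}
With $h(0)=1$ they define an order-preserving map $h\mapsto q\mapsto h$, whose
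iterates starting from $h\equiv1$ decrease. If $h\geq\frac12$ on $[0,1]$ then
$q(r)\geq\frac14\min\{1,1/r\}$, so the next iterate is again at least
$\frac12$ on $[0,1]$. Hence the iterates converge to a positive solution. Both
$h$ and $q$ are decreasing and $C^1$, and $h/2\leq q\leq h(0)/2$.

Let $f:=h+r^2q$. From \eqref{ode} we have $(rq)'=h^2/(4q)$ and $h'=-r(rq)'$.
Therefore
\[
f'=rq,\qquad f''=h^2/(4q),\qquad f-rf'=h.
\]
Since $h\leq1/(1+r^2/2)$, the increasing function
$f'(r)^2=\frac12\int_0^rxh^2dx$ is bounded. Multiplying $h,q,f$ by a constant
preserves \eqref{ode}, so we may assume instead that $f'(\infty)=1$. Then we
find successively that
\begin{gather*}
q\asymp(1+r)^{-1},\quad h\asymp(1+r)^{-3},\quad f''\asymp(1+r)^{-5},\quad
1-f'\asymp(1+r)^{-4},\\
f-r=\int_r^\infty(1-f')\asymp(1+r)^{-3},\qquad 1/h=r^3/12+O(1).
\end{gather*}
Define $V(m,t):=\sqrt t\,f(r)$, where $r=|m|/\sqrt t$. Its Hessian has radial
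and tangential eigenvalues $f''/\sqrt t$ and $q/\sqrt t$, and
$V_t=h/(2\sqrt t)$. This gives the equation for $V$. The radial eigenvalue of
$S$ is $2q/h\geq1$, and (i) follows.

For (ii), first take $t=1$. Under radial motion the eigenvalues of the Hessian
have logarithmic derivatives $O(1/(1+r))$; here we use $q'=(f''-q)/r$ for
$r\geq1$. Under tangential motion the derivative of the Hessian is
off-diagonal, with entry $(f''-q)/r=q'$, which is $O(1+r)$ times
$\sqrt{f''q}$. Unit radial and tangential vectors have $\|\cdot\|_{m,1}$-norms
of order $1/(1+r)$ and $1+r$. By scaling, for all $t$ and $m\neq0$,
\[
\pm\partial_v\nabla^2V\leq C\|v\|_{m,t}\nabla^2V,\qquad
\pm\partial_t\nabla^2V\leq(C/t)\nabla^2V.
\]
The same bounds follow for $V_t$ and $S$, and so for the norm itself.
Integrating them gives (ii).

For (iii), we have $\gamma=2qf'^2/(hf^2)$, which is $\frac16+O(1/f)$ by the
asymptotics above. Since $q$ decreases, \eqref{ode} gives
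$2q/h\leq1+r^2/4$. Also $rf'\leq f$. Finally
$(f'^2)'=rh^2/2\leq hf'\leq ff'$, so $f'^2\leq f^2/2$. Hence
$\gamma\leq\frac12+\frac14$.
\end{proof}

Let $\Delta^4\leq t\leq T$, and let $m$ be $\F_k$-measurable. If
$|m|\leq T^{10}$ then $S(m,t)$ is a shape, and we let $S\in\net$ approximate
it. Otherwise we let $S:=\Id$. We call the vector $F$ given by
Lemma~\ref{step} the \df{ideal step} from $(m,t)$ at level $k$. The step is
\df{regular} if $\G_k$ holds and $|m|\leq T^{10}$.

\begin{lemma}\label{taylor}
Let $F$ be the ideal step from $(m,t)$ at level $k$, and let
$0\leq t-t'\leq2\sigma\Delta$. Write $V$ and $V_t$ for the values at $(m,t)$.
If the step is regular, then
\begin{equation}\label{ideal}
\E_kV(m+F,t')=V+V_t\,\bigl(t'-t+\sigma\Delta+O(g)\bigr).
\end{equation}
If in addition $m=M_k$, then with $e:=M_{k-\Delta}-M_k-F$ and
$\varrho:=\E_k\min\{\|e\|_{m,t}^2,\|e\|_{m,t}\}$,
\begin{equation}\label{actual}
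\E_kV(M_{k-\Delta},t')\geq V+V_t\,(t'-t+\sigma\Delta-Cg)+c\,tV_t\,\varrho.
\end{equation}
\end{lemma}

\begin{proof}
We have $\|F\|_{m,t}\leq C\Delta/\sqrt t$. By Lemma~\ref{value}(ii), on the
segment from $m$ to $m+F$,
\begin{equation}\label{hess}
S^{1/2}\,\nabla^2V(\cdot,t')\,S^{1/2}=V_t\,\bigl(\Id+O(\Delta/\sqrt t)\bigr),
\end{equation}
and also $V(m,t')=V+V_t\,(t'-t+O(\Delta^2/t))$. Since $\Delta^2\leq\sqrt t$,
Taylor's theorem and Lemma~\ref{step}(i,ii) give \eqref{ideal}.

Write $x:=\|e\|_{m,t}$. The Hessian of $V(\cdot,t')$ is at least
$c\,tV_t\|\cdot\|_{m,t}^2$ on the ball of radius $c_0$ about $m+F$ in this
norm. Together with convexity, this yields
\[
V(M_{k-\Delta},t')\geq V(m+F,t')+\nabla V(m+F,t')\cdot e
+c\,tV_t\min\{x^2,x\}.
\]
By \eqref{hess}, the middle term equals
\[
\nabla V(m,t')\cdot e+V_t\,e\cdot S^{-1}F+O(V_t\Delta^2x).
\]
Now $\E_ke=0$, and $\E_k[e\cdot S^{-1}F]=O(g)$ by Lemma~\ref{step}(i--iii).
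Finally, $C\Delta^2x\leq\frac c2t\min\{x^2,x\}+O(1)$ because $t\geq\Delta^4$.
This gives \eqref{actual}.
\end{proof}

\section{Following the ideal steps}

From now on all levels $k$ are multiples of $\Delta$. Let
$\eta:=\lambda g/\Delta$, and for $k\geq k_0$ define a slow and a fast clock:
\[
t_k:=\Delta^4+(1-\eta)\sigma(k-k_0),\qquad t_k^+:=(1+\eta)\sigma k.
\]
For $k>k_0$, let $F_k$ be the ideal step from $(M_k,t_k)$ at level $k$. Define
$e_k$ and $\varrho_k$ as in Lemma~\ref{taylor}, except that $\varrho_k:=0$ if
the step is not regular. By \eqref{doob}, whp all these steps are regular.

\begin{lemma}\label{follow}
Whp, $\sum_{k_1<k\leq K/4}\varrho_k\leq\lambda^{-40}$.
\end{lemma}

\begin{proof}
Fix a level $l$ with $2k_1\leq l\leq K/2$, put $l':=l-\Delta$, and work on the
event $\{A_l\leq T\}$. We bound $A_l$ from below and from above.

\emph{Lower bound.} Since $\eta\Delta=\lambda g$, the inequality
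\eqref{actual} gives, for $k>k_0$,
\[
V(M_k,t_k)+c\,t_kV_t(M_k,t_k)\,\varrho_k
\preceq\E_kV(M_{k-\Delta},t_{k-\Delta})+T^{-20}.
\]
Here, when the step is not regular, we used Jensen's inequality instead. The
loss is then at most $C\Delta V_t$, which is always at most $C\Delta$, and is
at most $T^{-20}$ if $|M_k|>T^{10}$. For $k\geq k_1$ we have
$t_kV_t(M_k,t_k)\geq cW_k$, by Lemma~\ref{value}(i). At level $k_0$,
Lemmas~\ref{value}(i) and~\ref{bottom} give
\[
V(M_{k_0},\Delta^4)\leq A_{k_0}+\frac{C\Delta^8}{(1+A_{k_0})^3}
\preceq A_{k_0}+\frac C\Delta(A_{k_0}-|M_{k_0}|)+T^{-20}.
\]
Sum over $k_0<k\leq l'$, and note that
$\E_l(A_{k_0}-|M_{k_0}|)\leq\ex_l$. We obtain
\begin{equation}\label{lower}
\E_lV(M_{l'},t_{l'})+c\,\E_l\sum_{l/2\leq k<l}W_k\varrho_k
\preceq A_l+\frac C\Delta\ex_l+T^{-7}.
\end{equation}

\emph{Upper bound.} We build a competing martingale. Let
$\phi:=\varphi_{l-2g}$ and $M^*_{l'}:=\av{\phi*j}_{l'}$. For $k_0<k\leq l'$
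let $M^*_{k-\Delta}:=M_k^*+F_k^*$, where $F_k^*$ is the ideal step from
$(M_k^*,t_k^+)$ at level $k$. Let $I$ be what remains of $[-1,l-2g)$ when the
bands $I_k$ of these steps are removed. The oscillation of $\phi*j$ on
$B_{l'}$ is negligible by \eqref{shift}, as $2^{l'}\leq2^{-g}2^{l-2g}$. So
\eqref{split}, Lemma~\ref{step}(iv) and the martingale property of $Q$ give
\begin{align*}
A_l-\av{J_I}_l
&\approx\E_l\Bigl[Q_{l'}\cdot M^*_{l'}
+\sum_{k_0<k\leq l'}Q_{k-\Delta}\cdot F_k^*\Bigr]\\
&=\E_l[Q_{k_0}\cdot M^*_{k_0}]\leq\E_lV(M^*_{k_0},t^+_{k_0}).
\end{align*}
At each step we have
\[
\E_kV(M^*_{k-\Delta},t^+_{k-\Delta})\leq(1+T^{-9})V(M^*_k,t^+_k).
\]
For regular steps this follows from \eqref{ideal}. Off $\G_k$ it holds because
$F_k^*=0$. If $|M^*_k|>T^{10}$, it holds because $|F^*_k|\leq C\Delta$.

Next we claim that
$\E_lV(M^*_{l'},t)\preceq\E_lV(M_{l'},t)$ for $t=t^+_{l'}$. Let $\bar\jmath$
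be the function that equals the average of $j$ on each $l'$-block. By the
bound on $\nabla\phi$ and \eqref{shift},
$M^*_{l'}\approx\av{\phi*\bar\jmath}_{l'}$. So by Jensen's inequality,
$\E_lV(M^*_{l'},t)\preceq\av{\phi*V(\bar\jmath,t)}_l$. This differs from
$\av{V(\bar\jmath,t)}_l=\E_lV(M_{l'},t)$ by at most $4^{-l}$ times the
integral of $|\bar\jmath|+C\sqrt T$ over the $3\cdot2^{l-2g}$-neighbourhood of
$\partial B_l$. That is negligible by \eqref{shift}, which proves the claim.

Finally $|I|\leq1+k_0+\Delta+3gl/\Delta\leq4gl/\Delta$. So Lemma~\ref{crude}
applies with $\eps=\lambda^{-140}$ and $\theta=\eps\sqrt l$. There are at most
$T$ steps, and $\E_lV(M_{l'},t^+_{l'})\leq2T$. Altogether,
\begin{equation}\label{upper}
A_l\preceq\E_lV(M_{l'},t^+_{l'})+C\lambda^{-140}(\ex_l+W_l)+CT^{-7}.
\end{equation}

\emph{Comparison.} We have $0\leq t^+_{l'}-t_{l'}\leq C\eta\,t_{l'}$. By
Lemma~\ref{value}(i), then \eqref{lower} and $\E_l|M_{l'}|\geq|M_l|$,
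\begin{align*}
\E_l\bigl[V(M_{l'},t^+_{l'})-V(M_{l'},t_{l'})\bigr]
&\leq C\eta\,\E_l\bigl[V(M_{l'},t_{l'})-|M_{l'}|\bigr]\\
&\preceq C\eta\,\ex_l+T^{-7}.
\end{align*}
Combining this with \eqref{lower} and \eqref{upper}, and using
$W_l\geq T^{-3}$,
\[
\E_l\sum_{l/2\leq k<l}W_k\varrho_k\preceq C\lambda^{-140}(\ex_l+W_l).
\]
By Lemma~\ref{excess} and Markov's inequality, the sum is at most
$C\lambda^{-57}W_l$ with probability at least $1-C\lambda^{-3}$. With the same
probability $\max_{k\leq l}A_k\leq\lambda^3A_l$, by Doob's inequality, and
then $W_k\geq c\lambda^{-9}W_l$ in every term. Hence
\[
\P\Bigl(\sum_{l/2\leq k<l}\varrho_k>C\lambda^{-48}\Bigr)\leq C\lambda^{-3}.
\]
Now sum over the $O(\lambda)$ values $l=2k_1,4k_1,\dots$ that are at most
$K/2$.
\end{proof}

\section{Log-normal flux}

\begin{proof}[Proof of Proposition \ref{flux}]
We follow $L_k:=\log V(M_k,t_k)$ as $k$ decreases from $K/4$ to $k_1$. By
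\eqref{doob} and Lemma~\ref{value}(i), the variables $L_{K/4}-\lambda/2$ are
tight. Define the elapsed time $s_k:=\log(t_{K/4}/t_k)$. Summing over
multiples of $\Delta$, we have uniformly in $k$ that
\begin{equation}\label{clock}
\sum_{k<i\leq K/4}\frac{\sigma\Delta}{t_i}=s_k+o(1),\qquad
s_{k_1}=\lambda+O(\log\lambda).
\end{equation}
For a regular step write $L_{k-\Delta}-L_k=Z_k+Z_k'$, where
\[
Z_k:=\log V(M_k+F_k,t_{k-\Delta})-L_k.
\]
For other steps, which whp do not occur, put $Z_k=Z_k'=0$. Write
$\|\cdot\|:=\|\cdot\|_{M_k,t_k}$ and $\gamma_k:=\gamma(M_k,t_k)$.

We first show that the terms $Z_k'$ do not matter. We have $\gamma\leq1$ and
$tV_t\leq CV$ everywhere. By Lemma~\ref{value}(ii), the first two derivatives
of $\log V(\cdot,t_{k-\Delta})$ are therefore bounded with respect to
$\|\cdot\|$ on the ball of radius $\frac32c_0$ about $M_k$. So for a regular
step, on the event $\{\|e_k\|\leq c_0\}$,
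\[
Z_k'=\nabla\log V(M_k,t_{k-\Delta})\cdot e_k
+O\bigl(\|e_k\|\,\|F_k\|+\|e_k\|^2\bigr).
\]
Let $Z_k''$ be $Z_k'$ times the indicator of this event. Since $\E_ke_k=0$ and
$\E_k\|F_k\|^2\leq C\Delta/t_k$,
\begin{gather*}
\P(Z_k'\neq Z_k''\mid\F_k)+\E_k(Z_k'')^2\leq C\varrho_k,\\
|\E_kZ_k''|\leq C\varrho_k+C\sqrt{\varrho_k\Delta/t_k}.
\end{gather*}
Stop just before the running sum of the predictable variables $\varrho_k$
exceeds $\lambda^{-40}$; by Lemma~\ref{follow}, whp this never happens. Then
Doob's inequality, Cauchy--Schwarz and \eqref{clock} show that the partial
sums of the $Z_k'$ tend to $0$ uniformly, in probability.

Next, for a regular step,
\[
\exp Z_k-1=\frac{\nabla V}{V}(M_k,t_k)\cdot F_k+O(\Delta^2/t_k)
=O(\Delta/\sqrt{t_k}).
\]
By \eqref{ideal}, this has conditional mean $O(\lambda g/t_k)$. By
Lemma~\ref{step}(ii), and since $t_k\geq c\Delta^{12}$, its conditional second
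moment is $(\gamma_k\sigma\Delta+O(g))/t_k$, and its cube is $O(1/t_k)$.
Expanding the logarithm,
\[
\E_kZ_k=\frac{-\frac12\gamma_k\sigma\Delta+O(\lambda g)}{t_k},\qquad
\operatorname{Var}(Z_k\mid\F_k)=\frac{\gamma_k\sigma\Delta+O(g)}{t_k}.
\]
The error terms sum to $O(\lambda^2g/\Delta)=o(1)$. Put
\[
N_k:=\sum_{k<i\leq K/4}(Z_i-\E_iZ_i),\qquad
\Sigma_k:=\sum_{k<i\leq K/4}\gamma_i\frac{\sigma\Delta}{t_i}.
\]
Then $N$ is a martingale with increments $o(1)$, and whp, uniformly in $k$,
its predictable quadratic variation is $\Sigma_k+o(1)$ and
\begin{equation}\label{ito}
L_k=L_{K/4}+N_k-\tfrac12\Sigma_k+o(1).
\end{equation}

It remains to evaluate $\Sigma_{k_1}$. We have $\E N_k^2\leq s_k+1$. Doob's
inequality on dyadic ranges of $s_k$ shows that whp $|N_k|\leq s_k/20$
whenever $s_k\geq\lambda^{1/4}$. For such $k$, by \eqref{ito} and the bounds
$\gamma\leq\frac34$ and $V\geq c\sqrt t$,
\[
L_k-\tfrac12\log t_k\geq\bigl(\tfrac12-\tfrac38-\tfrac1{20}\bigr)s_k-C
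\geq c\lambda^{1/4}.
\]
So $\gamma_k=\frac16+O(\exp(-c\lambda^{1/4}))$ by Lemma~\ref{value}(iii).
Hence $\Sigma_{k_1}=\lambda/6+O(\lambda^{1/4})$ whp. By the martingale central
limit theorem \cite[Corollary 3.1]{hh}, $N_{k_1}/\sqrt{\lambda/6}$ is
asymptotically a standard Gaussian. By \eqref{ito}, so is
$(L_{k_1}-5\lambda/12)/\sqrt{\lambda/6}$.

Finally, Lemma~\ref{excess} gives $A_{k_1}-|M_{k_1}|\leq\lambda^{80}W_{k_1}$
whp, which implies the second assertion. It also shows, with
Lemma~\ref{value}(i), that both $A_{k_1}$ and $\exp L_{k_1}$ are within
$\lambda^C$ of $|M_{k_1}|$. As $\exp L_{k_1}\geq T^{2/5}$ whp, we conclude
that $\log A_{k_1}-L_{k_1}\to0$ in probability.
\end{proof}

\section{Edges and cells}

In this section we write $B,A,M$ for the objects at level $k_1$. We put
$H:=k_1$ and $\omega:=M/|M|$. Whp $T^{1/3}\leq A\leq T$. Since
$\log H=O(\log\lambda)$, by Proposition~\ref{flux} it suffices to show that
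each length in Theorem~\ref{main} is within a factor $H^C$ of $A$ whp. For a
unit vector $\omega'$, define the \df{needle}
\[
N(\omega',\ell,\eps):=\{v\in\R^2:|v|\leq\ell,\ |v|-v\cdot\omega'\leq\eps\}.
\]
The component $v_\perp$ of any vector $v$ across $\omega'$ satisfies
\begin{equation}\label{perp}
v_\perp^2\leq2|v|\,(|v|-v\cdot\omega').
\end{equation}
So the needle lies in a rectangle centred at $0$ with sides $2\ell$ and
$2\sqrt{2\ell\eps}$, which has area less than $6\sqrt{\ell^3\eps}$.

\begin{proof}[Proof of Theorem \ref{main}(b)]
Choose $x$ uniformly from the points of $\nu$ in $B$, and let $x+v$ be its
partner. We have $\nu(B)/\leb B\to1$ in probability, and any given site lies
in $B$ with probability at most $(1+o(1))\leb B/n$. Hence this edge can be
coupled to agree whp with a uniformly chosen edge.

Whp $x$ is at distance at least $2T^2$ from $\partial B$. The sum of
$\min\{|v|,\operatorname{dist}(x,\partial B)\}$ over all choices of $x$ is at
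most $A\,\leb B$. By Markov's inequality, whp $|v|\leq\lambda A$, and the edge
lies in $B$.

The sum of $|v|-v\cdot\omega$ over the edges lying in $B$ is at most
$(A-|M|)\leb B$. By Proposition~\ref{flux} and Markov's inequality, whp
$|v|-v\cdot\omega\leq H^4A^{-3}$. So whp, either $|v|>A/H^2$, or
\begin{equation}\label{short}
v\in N(\omega,A/H^2,H^4A^{-3}).
\end{equation}
This needle lies in a rectangle of area less than $6/H$. Whatever the values
of $\omega$ and $A\in[T^{1/3},T]$, it therefore lies in one of a fixed family
of $T^C$ rectangles $R$ of area at most $C/H$ and diameter at most $T$. For
each such $R$, consider the number of pairs $(x',y')$ with $x'\in B$ a point
of $\nu$ and $y'\in x'+R$ a point of $\mu$, divided by $\leb B$. In the
Poisson model this has mean $\leb R$ and variance at most $T^C/\leb B$. So whp
it is at most $C/H$ for every $R$. Thus \eqref{short} has probability $o(1)$,
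and whp $A/H^2\leq|v|\leq\lambda A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
Write $v(x):=\Phi(x)-x$. The preceding argument applies to $v(U)$, with
integrals in place of sums. Its last step is now simpler, since the set of
$x$ for which $\Phi(x)\in B$ and $v(x)$ lies in a given needle has area at
most $\mu(B)$ times that of the needle. Thus whp
$A/H^2\leq|v(U)|\leq\lambda A$. This proves the assertion about the distance,
and the lower bound on the diameter. It also shows that whp the set
\[
E:=\{x\in B:|v(x)|>\lambda A\}
\]
has area $o(\leb B)$.

It remains to rule out long thin spikes. Put $\ell:=AH^2$ and $d:=H^2/\ell$.
Call a point $y\in B$ of $\mu$ \df{long} if it is at distance at least $T^2$
from $\partial B$ and its cell has diameter greater than $8\ell$. Cells have
unit area, and whp $\Phi(U)$ lies in $B$ at distance at least $T^2$ from
$\partial B$. So it suffices to show that whp there are at most $C\leb E$ long
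points.

We may assume that every rectangle in $B$ of diameter at most $T^2$ and area
between $H^2$ and $C_2H^2$ contains at most $CH^2$ points, where $C_2$ is a
large constant and $C$ depends on $C_2$. Indeed, each of them lies in one of
$T^C4^H$ fixed rectangles of comparable area, and each of those has too many
points with probability at most $Ce^{-H^2}$.

If $y$ is long, then $u_0$ increases at unit rate along some segment from
$y-4\ell\omega_y$ to $y$, where $|\omega_y|=1$. Take coordinates $(s,h)$ along
and across $\omega_y$, with origin at the midpoint of this segment, and let
\[
R_y:=\{|s|\leq\ell/2,\ |h|\leq d\},\qquad\leb R_y=2H^2.
\]
Comparing with the two ends of the segment, we find that
\[
|u_0(s,h)-u_0(0,0)-s|\leq h^2/(2\ell)\qquad\text{for }|s|\leq\ell.
\]
For almost every $x\in R_y\setminus E$, the vector $v=v(x)$ has
$|v|\leq\lambda A\leq\ell/8$ and $|v|=u_0(x+v)-u_0(x)$. Hence
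\[
|v|-v\cdot\omega_y\leq\frac{d^2+(d+|v_\perp|)^2}{2\ell}
\leq\frac{3d^2}{2\ell}+\frac{v_\perp^2}\ell.
\]
With \eqref{perp}, this gives $v\in N(\omega_y,\lambda A,2d^2/\ell)$ and
$|v_\perp|\leq d$. This needle has area at most $C\lambda^{3/2}/H=o(1)$, and
$\Phi(x)$ is one of the at most $CH^2$ points in the double of $R_y$. So
$\leb(R_y\setminus E)=o(H^2)$, and therefore $\leb(R_y\cap E)\geq H^2$.

Choose a maximal family of long points whose rectangles $R_y$ are disjoint. It
has at most $\leb E/H^2$ members. For any long $y'$, the rectangle $R_{y'}$
meets $R_y$ for some member $y$. The two segments then come within distance
$2d$ of each other, at points at least $3\ell/2$ from their ends. They cannot
cross transversally at an interior point, because $u_0$ is $1$-Lipschitz and
increases at unit rate along both. So the angle between their lines is at most
$Cd/\ell$, and $y'$ lies in the dilation of $R_y$ by an absolute constant. If
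$C_2$ was chosen large enough, this dilation contains at most $CH^2$ points.
Hence there are at most $C\leb E$ long points, and whp $D\leq8AH^2$.
\end{proof}

\end{document}
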